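# Invariant $L$–positive sets for operators of slow growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unitary operator on a Krein space whose powers are bounded leaves some linear maximally $L$–positive set invariant. We prove that no weaker bound on the powers will do: they can grow as slowly as we please while $\{0\}$ is the only invariant $L$–positive or $L$–negative set, linear or not. More precisely, a bound of at most polynomial growth on the powers, together with a compact subset of the circle containing the spectrum, guarantees an invariant maximally $L$–positive subspace exactly when the bound is bounded or the set is countable. The proof also shows that Phillips's extension problem has a negative answer for Boolean algebras of projections.

## 1. Introduction

Our starting point is the theorem of Simons [16, Theorem 7.2(a)] that, in a Banach SNL space satisfying the surjectivity hypothesis, *a closed linear $L$–positive set is maximal exactly when its polar subspace is negative*. This contains the Brezis–Browder theorem. In Krein spaces the criterion goes back to Phillips [13], who was concerned with a harder question: can the maximal subspace be chosen invariant under a given unitary operator, or under a given commutative symmetric algebra?

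For a single operator, the answer is affirmative when one index of the space is finite (Pontryagin [14]), when an off–diagonal corner of the operator is compact (Krein [8], Langer [9]), when the operator is definitizable (Langer [10]), and when its powers are bounded (Phillips [13]). See [2], [7], [12] and [15] for the history and for extensions.

Hilbert space operators without invariant subspaces have recently been constructed [4], so one may expect the answer to be negative for sufficiently wild operators. Such examples cannot decide the question for operators whose positive and negative powers grow polynomially. By the theorems of Wermer [17] and Gelfand–Hille [6], those always have invariant subspaces, and the issue is whether any of these subspaces has a sign. We settle this case. The following appears as Theorem 8.3.

*Let $Z$ be a compact subset of the unit circle, and let $\gamma(n)>1$ be nondecreasing and of at most polynomial growth. Every $L$–unitary operator $U$ with $\sigma(U)\subset Z$ and $\|U^n\|\le\gamma(n)$ has an invariant linear maximally $L$–positive set if, and only if, $\gamma$ is bounded or $Z$ is countable. In all other cases there is such a $U$ for which no nonzero vector has an $L$–positive or $L$–negative orbit.*

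Section 2 fixes the notation, and Section 3 proves the two positive statements. Section 4 contains a consequence of the minimax theorem, and a lemma showing that a certain majority rule on a random tree has no measurable solution. In Sections 5 and 6 we construct a Boolean algebra of projections indexed by that tree. The main work is in Section 7, where we show that an invariant maximally $L$–positive subspace and its polar would together solve the majority rule. In Section 8 we pass to a single operator, and give the consequence for monotone sets.

Several ingredients have antecedents. The use of localized approximate eigenvectors of shifts is in the spirit of Berg [3]. Lemma 4.3 is related to the failure of "endogeny" studied by Aldous and Bandyopadhyay [1]. Multipliers are used in [11] to turn a hyperinvariant subspace into an impossible measurable object. The example of [4] is also built from finite blocks, and we claim no priority for that general scheme. No result from these four papers is needed below.

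## 2. Krein spaces and polar subspaces

**Definition 2.1.** A *Krein space* $(B,L)$ is a complex Hilbert space $B$ with a self–adjoint operator $L$ such that $L^2=1$. Inner products are linear in the first variable. We put $[x,y]:=\langle Lx,y\rangle$ and $q_L(x):=\frac12[x,x]$. A nonempty set $A\subset B$ is *$L$–positive* if $q_L(x-y)\ge0$ for all $x,y\in A$, and *maximally $L$–positive* if it is not properly contained in another $L$–positive set. We define *$L$–negative* similarly, and *neutral* means both positive and negative. We use the same letter $L$ for all Krein spaces.

Subspaces are complex linear. With the pairing $\operatorname{Re}\langle\cdot,\cdot\rangle$, a nonzero Krein space is a Banach SNL space in the sense of [16], it is its own SNL dual, and the polar $A^0$ of a subspace is its orthogonal complement. Write
$$A':=L(A^0)=\{y\in B:\ [x,y]=0\text{ for all }x\in A\}.$$
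Since $q_L\circ L=q_L$, [16, Theorem 7.2(a)] says that, for a closed $L$–positive subspace $A$,
$$A\text{ is maximally $L$–positive}\iff A'\text{ is $L$–negative.}\tag{1}$$
For every closed subspace $A$, we have $A''=A$ and
$$\operatorname{dist}(z,A)=\sup\{|[y,z]|:\ y\in A',\ \|y\|\le1\}.\tag{2}$$

**Definition 2.2.** A bounded operator $a$ is *$L$–symmetric* if $[ax,y]=[x,ay]$ for all $x,y$. A bounded bijection $U$ is *$L$–unitary* if $[Ux,Uy]=[x,y]$ for all $x,y$. In this case $U^{-1}=LU^*L$, so $\|U^{-n}\|=\|U^n\|$. A set $A$ is *invariant* under $a$ if $a(A)\subset A$. A basis $(f_i)$ of a finite dimensional Krein space is *$L$–orthonormal* if $[f_i,f_j]=\pm\delta_{ij}$.

The next lemma is standard.

**Lemma 2.3.** *Let $K$ be a closed neutral subspace of $B$. Then $B_K:=K'\ominus K$ is a Krein space, and the orthogonal projection $Q\colon K'\to B_K$ preserves $[\cdot,\cdot]$. An operator $a$ leaving $K$ and $K'$ invariant induces an operator $a_K$ on $B_K$ with $a_KQ=Qa$. The map $a\mapsto a_K$ is a contractive unital homomorphism.*

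**Proof.** We have $K\subset K'$ and $B_K=(K+LK)^0$, which is invariant under $L$. The remaining assertions hold because $Q$ has kernel $K$ and $[K,K']=\{0\}$. ∎

## 3. Bounded powers and countable spectrum

We include the short proof of Phillips's result.

**Theorem 3.1.** *An $L$–unitary operator $U$ with bounded powers has an invariant maximally $L$–positive subspace.*

**Proof.** A Banach limit of $\langle U^nx,U^ny\rangle$ is an equivalent inner product $\langle x,y\rangle_1$ for which $U$ is unitary. Write $[x,y]=\langle Tx,y\rangle_1$. Then $T$ is invertible, is self–adjoint for the new inner product, and commutes with $U$. If $A$ is its positive spectral subspace, then $A'$ is its negative spectral subspace. Now apply (1). ∎

We shall use the **Gelfand–Hille theorem** [6]: *if $\sigma(T)=\{1\}$ and $\|T^n\|=O(|n|^p)$ as $n\to\pm\infty$, then $T-1$ is nilpotent.*

**Theorem 3.2.** *Let $U$ be $L$–unitary, with countable spectrum and $\|U^n\|=O(n^p)$ for some $p$. Then every invariant $L$–positive subspace is contained in an invariant maximally $L$–positive subspace.*

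**Proof.** The set $Z:=\sigma(U)$ lies in the unit circle and has connected complement in $\mathbb C$. Call an operator *tame* if its spectrum lies in $Z$ and its positive and negative powers grow at most polynomially. By Runge's theorem, the resolvents of a tame operator are limits of polynomials in it. So tameness passes to closed invariant subspaces and to quotients. A tame operator on a nonzero space has an eigenvector: apply the Gelfand–Hille theorem on the Riesz subspace of an isolated spectral point.

By Zorn's lemma, the given subspace lies in a subspace $A$ that is maximal among invariant $L$–positive subspaces. It is closed, and $U(A)=A$. Suppose that $A$ is not maximally $L$–positive. By (1), there is $y\in A'$ with $[y,y]>0$.

Let $H$ be the Hilbert space obtained from $(A,[\cdot,\cdot])$ by factoring out null vectors and completing. Let $j\colon A\to H$ be the canonical map, and let $V$ be the unitary operator on $H$ with $Vj=jU$. If $\lambda\notin Z$, choose a polynomial $g$ with $|g(\lambda)|>1>\max_Z|g|$. Then $g(V)^njx=jg(U)^nx\to0$ for all $x\in A$. Hence the spectral projection of $V$ for the open set $\{|g|>1\}$ vanishes, and $\lambda\notin\sigma(V)$. Thus $V$ is tame.

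In the Krein space $(B\oplus H,\,L\oplus-1)$, the graph $K$ of $j$ is closed, neutral and invariant under $(U\oplus V)^{\pm1}$. Lemma 2.3 gives a tame $L$–unitary operator $U_1$ on $B_1:=K'\ominus K$. Since $(y,0)\in K'$, the space $B_1$ is not $L$–negative.

We claim that every eigenvector $e$ of $U_1$ satisfies $[e,e]<0$. Otherwise $Q^{-1}(\mathbb Ce)$ is invariant and $L$–positive. Its projection to $B$ has the same properties and contains $A$, so it equals $A$. Hence $e=Q(x,u)$ with $x\in A$. Then $(0,u-jx)\in K'$, which forces $u=jx$ and $e=0$. This proves the claim.

Eigenvectors for distinct unimodular eigenvalues are $[\cdot,\cdot]$–orthogonal. So the closed span $Y$ of all eigenvectors of $U_1$ is $L$–negative, and $Y\ne B_1$. The nonzero invariant subspace $Y'$ contains an eigenvector $e$. Then $e\in Y\cap Y'$, so $[e,e]=0$, contrary to the claim. ∎

## 4. Two lemmas on measurable sets

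**Lemma 4.1.** *Let $X$ and $Y$ be bounded linear maps from Hilbert spaces into $L^2$ of a probability space. Suppose that $\int|Xx|\,|Yy|\le\varepsilon\|x\|\|y\|$ for all $x,y$. Then there is a measurable set $C$ such that, for all $x,y$,*
$$\int_C|Xx|^2\le4\varepsilon\|x\|^2\quad\text{and}\quad\int_{C^c}|Yy|^2\le4\varepsilon\|y\|^2 .$$

**Proof.** Consider the pairs of finite sums $\rho=\sum|Xx_i|^2$, $\tau=\sum|Yy_j|^2$ with $\sum\|x_i\|^2\le1$ and $\sum\|y_j\|^2\le1$. They form a convex set. If $g_i,g_j'$ are independent standard complex Gaussian variables, then
$$\frac\pi4\int\sqrt{\rho\tau}=\mathbb E\int\Big|X\sum g_ix_i\Big|\,\Big|Y\sum g'_jy_j\Big|\le\varepsilon .$$
Consequently
$$\min_{0\le\phi\le1}\int\big(\phi\rho+(1-\phi)\tau\big)=\int\min(\rho,\tau)\le2\varepsilon.$$
The functions $\phi$ form a weak\* compact convex subset of $L^\infty$. The minimax theorem [5] therefore gives one $\phi$ for which the bound $2\varepsilon$ holds for all $(\rho,\tau)$. Take $C:=\{\phi\ge\frac12\}$. ∎

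**Notation 4.2.** Given positive integers $b_N,c_N$ $(N\ge1)$, define recursively
$$\nu_0:=1,\qquad \ell_N:=10^{N+2}\nu_{N-1}^2,\qquad k_N:=2c_N+\ell_Nb_N,\qquad\nu_N:=k_N\nu_{N-1}.$$
Let $W_N:=\prod_{M=1}^N\{1,\dots,k_M\}$ be the set of *words* of length $N$. It has $\nu_N$ elements, and $W_0=\{\emptyset\}$. The *children* of $w\in W_{N-1}$ are the words $wi$ with $1\le i\le k_N$. Put
$$\Omega_N:=\{1,\dots,\ell_N\}^{W_{N-1}},\qquad m_N:=|\Omega_N|,\qquad\Omega_{>N}:=\prod_{M>N}\Omega_M .$$
These spaces carry the uniform product probabilities, denoted by $\mathbb P$. The formula $\bar s_w:=\ell_N+1-s_w$ defines an involution of $\Omega_N$ without fixed points. It induces a measure preserving involution $t\mapsto\bar t$ of each $\Omega_{>N}$. We write points of $\Omega_{>N-1}$ as $(s,t)$, with $s\in\Omega_N$ and $t\in\Omega_{>N}$.

Suppose that a measurable set $I_w\subset\Omega_{>|w|}$ is given for every word $w$. For $w\in W_{N-1}$, put
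$$h_w(t):=\#\{i:\ t\in I_{wi}\},\qquad\widehat I_w:=\{(s,t):\ h_w(t)\ge c_N+b_Ns_w\}.\tag{3}$$
Thus $\widehat I_w$ is a majority vote of the children of $w$, and the coordinate $s_w$ decides close votes.

**Lemma 4.3.** *Suppose that*
$$\sqrt{k_N}\ge10^{N+2}\nu_{N-1}\ell_Nb_N\qquad(N\ge1).\tag{4}$$
*Then no family $(I_w)$ satisfies, for all $N\ge1$ and $w\in W_{N-1}$,*
$$\tfrac38\le\mathbb P(I_w)\le\tfrac12\quad\text{and}\quad\mathbb P\big(I_w\,\triangle\,\widehat I_w\big)\le3/\ell_N.\tag{5}$$

**Proof.** Suppose that $(I_w)$ is such a family, and regard all the sets as events in $\Omega_{>0}$. Let $\mathcal F_M$ be the $\sigma$–algebra generated by the coordinates in $\Omega_{>M}$. For every event $C$, $\mathbb P(C\mid\mathcal F_M)\to\mathbb P(C)$ in $L^1$, as one sees by approximating $C$ by cylinder sets. From (5),
$$\beta_N:=\sum_{|v|\ge N}\mathbb P\big(I_v\triangle\widehat I_v\big)\le\sum_{M\ge N}\frac{3\nu_M}{\ell_{M+1}}\le\frac{4\cdot10^{-N-3}}{\nu_N}.$$

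We first show that close votes are rare. Fix $w\in W_{N-1}$ and $M>N$. Put $I^M_v:=I_v$ for $|v|=M$, and define $I_v^M$ for $N\le|v|<M$ by applying the rule (3) to the sets $I^M_{vi}$. Outside one event of probability at most $\beta_N$, the sets $I_v^M$ and $I_v$ agree for all these $v$.

The event $I^M_{wi}$ is determined by $\mathcal F_M$ and the coordinates $s_v$ for which $v$ begins with $wi$ and $|v|<M$. These groups of coordinates are disjoint for distinct $i$. So the events $I^M_{wi}$ are conditionally independent given $\mathcal F_M$. Their conditional probabilities $p_i$ satisfy $\mathbb E|p_i-\mathbb P(I_{wi})|\le\beta_N+o(1)$ as $M\to\infty$. By Markov's inequality, all the $p_i$ lie in $[\frac14,\frac34]$ except with probability at most $8k_N\beta_N+o(1)$.

By Fourier inversion, a sum of $k$ independent Bernoulli variables with parameters in $[\frac14,\frac34]$ takes any given value with probability at most
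$$\frac1{2\pi}\int_{-\pi}^{\pi}\exp\Big(-\frac{3k\theta^2}{8\pi^2}\Big)\,d\theta\le\frac2{\sqrt k}.$$
Letting $M\to\infty$ and using (4), we obtain
$$\mathbb P\big(c_N\le h_w<c_N+\ell_Nb_N\big)\le9k_N\beta_N+\frac{2\ell_Nb_N}{\sqrt{k_N}}\le\frac{56\cdot10^{-N-3}}{\nu_{N-1}}.$$

The sum of these bounds over all words, together with $\beta_0$, is less than $\frac1{10}$. Hence, outside an event of probability less than $\frac1{10}$, each $I_w$ occurs exactly when at least half of the $I_{wi}$ occur. So, for every $M$, the indicator of $I_\emptyset$ is within $\frac1{10}$ in $L^1$ of an $\mathcal F_M$–measurable function. It is therefore within $\frac15$ of $\mathbb P(I_\emptyset\mid\mathcal F_M)$. Letting $M\to\infty$ gives $2p(1-p)\le\frac15$ for $p:=\mathbb P(I_\emptyset)$, which contradicts (5). ∎

## 5. A finite dimensional block

Let $m,n,c$ be positive integers, and put $k:=2c+mn$. Let $G:=\mathbb C^k$, with standard basis $g_1,\dots,g_k$ and $g_0:=0$. Define
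$$Lg_r:=g_{k+1-r},\qquad Sg_r:=g_{r-1},\qquad F_h:=\operatorname{span}\{g_1,\dots,g_h\}.$$
Then $LSL=S^*$, and $F_0=\{0\},F_1,\dots,F_k$ are the only $S$–invariant subspaces.

For $1\le j\le m$, put $\alpha_j:=\pi(2j-m-1)/m$, $\theta_j:=e^{\mathrm i\alpha_j}$ and
$$u_j:=\frac1{\sqrt n}\sum_{r=c+(j-1)n+1}^{c+jn}e^{\mathrm i\alpha_j(r-(k+1)/2)}g_r .$$
The $\theta_j$ are distinct, the $u_j$ are orthonormal, and $Lu_j=u_{m+1-j}$. So the orthogonal projection $P$ onto their span commutes with $L$.

Define a contraction $\Lambda$, commuting with $P$, by $\Lambda u_j:=\theta_ju_j$ and $\Lambda:=(1-P)S$ on $\ker P$. Both $\|Su_j-\theta_ju_j\|$ and $\|S^*u_j-\bar\theta_ju_j\|$ are at most $\sqrt{2/n}$. Since $S-\Lambda=(SP-\Lambda P)+(PS-P\Lambda)(1-P)$, we get
$$\|S-\Lambda\|\le3\sqrt{m/n}.\tag{6}$$

For $\delta>0$, the tridiagonal operator $S_\delta:=S+\delta^2S^*$ is $L$–symmetric. Its eigenvalues $\lambda_i=2\delta\cos\frac{\pi i}{k+1}$ $(1\le i\le k)$ are real and distinct. So it has an $L$–orthonormal basis of eigenvectors $v_1,\dots,v_k$.

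**Lemma 5.1.** *Fix $m,n,c$ and $\eta>0$. The following hold for all sufficiently small $\delta$.*

(a) *If $x$ lies in the span of $h$ of the vectors $v_i$, then $\operatorname{dist}(x,F_h)\le\eta\|x\|$.*

(b) *If $x,y\in G$ and $j>j'$, then*
$$|\langle x,u_j\rangle|\,|\langle y,Lu_{j'}\rangle|\le\eta\Big(\|x\|\|y\|+\sum_i|[x,v_i]|\,|[y,v_i]|\Big).$$

**Proof.** (a) Any limit, as $\delta\to0$, of $h$–dimensional $S_\delta$–invariant subspaces is $S$–invariant, and so equals $F_h$. The result follows from the compactness of the Grassmannian.

(b) Suppose that the inequality fails, for fixed $j>j'$, along a sequence $\delta\to0$ with unit vectors $x_\delta\to x$ and $y_\delta\to y$. Then $\langle x,u_j\rangle\ne0$, $\langle y,Lu_{j'}\rangle\ne0$, and the sums over $i$ are at most $1/\eta$. Expansion in the basis $(v_i)$ gives $|[S_\delta^rx_\delta,y_\delta]|\le(2\delta)^r/\eta$. Hence $[S^rx,y]=0$ for all $r\ge1$.

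Let $h$ be least with $x\in F_h$. The vectors $S^rx$ $(r\ge1)$ span $F_{h-1}$. Since $h>c+(j-1)n$, this space contains $u_{j'}$. So $[u_{j'},y]=0$, a contradiction. ∎

**Lemma 5.2.** *There are polynomials $\varphi_1,\dots,\varphi_m$, depending only on $m$, such that $\varphi_j(0)=0$, $\varphi_j(\theta_i)=\delta_{ij}$, and $\sum_j|\varphi_j|\le\frac32$ on the closed unit disc.*

**Proof.** Let $\psi_j$ be Lagrange polynomials with the required values. Then $\sum|\psi_j|<\frac32$ on a neighborhood of $\{\theta_1,\dots,\theta_m\}$. Take $\varphi_j(z):=\psi_j(z)\big((1+\bar\theta_jz)/2\big)^p$ with $p$ large. ∎

## 6. A Boolean algebra of projections

We construct inductively integers $b_N,c_N$, finite dimensional Krein spaces $B_N$ with $L$–orthonormal bases $(f_w)_{w\in W_N}$, and numbers $\varepsilon_N>0$. We start with $B_0:=\mathbb C$, $L:=1$, $f_\emptyset:=1$ and $\varepsilon_0:=\frac13$.

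At each stage we use the following notation. The $L$–symmetric idempotents $E_wx:=[f_w,f_w]\,[x,f_w]f_w$ span a commutative algebra $\mathcal A_N$. For $a=\sum\alpha_wE_w$, put $r(a):=\max|\alpha_w|$.

By Sylvester's law of inertia, some $L$–unitary operator $D_N$ carries $(f_w)$ to an orthonormal basis of eigenvectors of $L$. Put $d_N:=\|D_N\|=\|D_N^{-1}\|\ge1$. Then $\|f_w\|\le d_N$, $\|E_w\|\le d_N^2$, and the operators $D_NE_wD_N^{-1}$ are mutually orthogonal self–adjoint projections.

**The parameters at stage $N$.** Write $D:=D_{N-1}$, $d:=d_{N-1}$, $\ell:=\ell_N$ and $m:=m_N$. These are already determined. Put
$$\eta:=\varepsilon_{N-1}^2/(20m^2d^4).\tag{7}$$
We take a block $G=G_N$ from Section 5, choosing $n$, then $c=c_N$, then $\delta$. By (6), we can choose $n$ so large that, for every $c$ and all small $\delta$,
$$\nu_{N-1}d^4\sum_j\|\varphi_j(S_\delta)-\varphi_j(\Lambda)\|\le2^{-N}.\tag{8}$$
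Put $b=b_N:=mn/\ell$, so that $k=k_N$. Choose $c$ so large that (4) holds. Finally, choose $\delta$ so small that (8) and the conclusions of Lemma 5.1 hold, and
$$\sum_j|\varphi_j(\lambda_i)|\le\tfrac12\qquad(1\le i\le k).\tag{9}$$

**The space at stage $N$.** Each $w\in W_{N-1}$ gets its own ordering of $\Omega_N$, namely a lexicographic order in which the coordinate $w$ is compared first. Let $j_w(s)\in\{1,\dots,m\}$ be the rank of $s$ in that order. Then $j_w(\bar s)=m+1-j_w(s)$. Also $j_w(s)-1\ge(s_w-1)m/\ell$, so
$$h\le c+b(s_w-1)\ \Longrightarrow\ u_{j_w(s)}\perp F_h.\tag{10}$$

Fix $w_0\in W_{N-1}$, put $e_s:=u_{j_{w_0}(s)}$, and let $P_s$ be the orthogonal projection onto $\mathbb Ce_s$. Then $Le_s=e_{\bar s}$. Let $V_w$ be the unitary operator on $G$ that fixes $\ker P$ pointwise and satisfies $V_wu_{j_w(s)}=e_s$. It commutes with $L$ and $P$.

Let $B_N:=B_{N-1}\otimes G$, with the operator $L\otimes L$. Put
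$$R:=1\otimes P+D\otimes(1-P),\qquad f_{wi}:=R(f_w\otimes V_wv_i).$$
The operator $R$ is $L$–unitary and $\|R^{\pm1}\|\le d$. So $(f_{wi})$ is an $L$–orthonormal basis of $B_N$. We finish the stage by choosing $\varepsilon_N>0$ with
$$\varepsilon_N\le\frac1{3d_N}\quad\text{and}\quad\varepsilon_N\sum_i\|v_i\|\le\frac1{10d}.\tag{11}$$

**The limit.** The unit vector $\xi_N:=m^{-1/2}\sum_se_s$ is fixed by $L$. Embed $B_{N-1}$ in $B_N$ by $x\mapsto x\otimes\xi_N$. Let $B_\infty$ be the Krein space obtained by completing $\bigcup B_N$.

Identify the range of $P$ with $L^2(\Omega_N)$ by $e_s\leftrightarrow\sqrt m\,\chi_{\{s\}}$, so that $\xi_N$ becomes the constant function $1$. Making this identification at every stage after $N$ exhibits $L^2(\Omega_{>N};B_N)$ as a closed $L$–invariant subspace of $B_\infty$. On that subspace,
$$[x,y]=\int[x(t),y(\bar t)]\,dt.\tag{12}$$
We write $x^N$ for the orthogonal projection of $x\in B_\infty$ onto it. For a bounded function $a$ from $\Omega_{>N}$ to the operators on $B_N$, let $\mu_N(a)$ be the operator $x\mapsto a(\cdot)x^N(\cdot)$ on $B_\infty$.

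We embed $\mathcal A_{N-1}$ in $\mathcal A_N$ by
$$a\longmapsto R(a\otimes1)R^{-1}=a\otimes P+DaD^{-1}\otimes(1-P).$$
This sends $E_w$ to $\sum_iE_{wi}$, preserves $r(a)$, and extends the action of $a$ on $B_{N-1}$. The second summand has norm $r(a)$. By iteration, each $a\in\mathcal A_N$ extends to a bounded operator on $B_\infty$, still written $a$. It acts pointwise on $L^2(\Omega_{>N};B_N)$, and acts on the orthogonal complement with norm at most $r(a)$. In particular, the extension has the same norm as $a$, and
$$\|a-\mu_N(a)\|\le r(a).\tag{13}$$
Put $\mathcal A:=\bigcup\mathcal A_N$.

The point of the next lemma is that its bounds do not depend on the norms of the $a_s$, which may be very large.

**Lemma 6.1.** *Let $a_s\in\mathcal A_{N-1}$ and $r(a_s)\le1$ for all $s\in\Omega_N$. Then there is $a\in\mathcal A_N$ with $r(a)\le\frac12$ such that the operator $\Delta:=a-\sum_sa_s\otimes P_s$ on $B_N$ satisfies*
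$$\|\Delta\|\le2\quad\text{and}\quad\|\Delta(1\otimes P)\|\le2^{-N}.$$

**Proof.** Write $a_s=\sum_w\alpha_{w,s}E_w$, and put $p_w:=\sum_s\alpha_{w,s}\varphi_{j_w(s)}$. Define
$$a:=R\Big(\sum_wE_w\otimes V_wp_w(S_\delta)V_w^{-1}\Big)R^{-1}=\sum_{w,i}p_w(\lambda_i)E_{wi}.$$
By (9), $r(a)\le\frac12$. Let $a^\circ$ be given by the first expression with $\Lambda$ in place of $S_\delta$. By (8), $\|a-a^\circ\|\le2^{-N}$. Since $p_w(\theta_{j_w(s)})=\alpha_{w,s}$,
$$a^\circ=\sum_sa_s\otimes P_s+\sum_wDE_wD^{-1}\otimes p_w(\Lambda)(1-P).$$
The last sum is an orthogonal direct sum, and it vanishes on the range of $1\otimes P$. By von Neumann's inequality and Lemma 5.2, its norm is at most $\frac32$. ∎

## 7. Invariant subspaces and their polars

**Lemma 7.1.** *Every $\mathcal A$–invariant $L$–positive or $L$–negative subspace of $B_\infty$ is neutral.*

**Proof.** Let $x$ belong to such a subspace. The numbers $[E_wx,x]=[E_wx,E_wx]$ are all nonnegative or all nonpositive. So $|[ax,x]|\le r(a)\,|[x,x]|$ for all $a\in\mathcal A$.

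Let $a_N$ be given by Lemma 6.1 with every $a_s$ equal to $1$. Then $\|a_N\|\le3$, and $\|a_Ny-y\|\le2^{-N}\|y\|$ for $y\in B_{N-1}$. Thus $a_N\to1$ strongly, and $|[x,x]|\le\frac12|[x,x]|$. ∎

For $x\in B_\infty$ and $w\in W_N$, define $x_w\in L^2(\Omega_{>N})$ by $x_w(t):=[x^N(t),f_w]$. The next lemma turns the orthogonality of $A$ and $A'$ into a bound on pointwise products.

**Lemma 7.2.** *Let $A$ be an $\mathcal A$–invariant subspace of $B_\infty$, $x\in A$ and $y\in A'$. Then, for every $N$,*
$$\sum_{w\in W_N}\int|x_w(t)|\,|y_w(\bar t)|\,dt\le4\|x\|\|y\|.\tag{14}$$

**Proof.** Let $a^{(0)}(t)=\sum_w\alpha_w(t)E_w$, where $|\alpha_w|\le1$ and the $\alpha_w$ depend only on the first $p$ factors of $\Omega_{>N}$. Apply Lemma 6.1 in the first variable, for each value of the others. This gives a function $a^{(1)}\colon\Omega_{>N+1}\to\mathcal A_{N+1}$ of $p-1$ variables. Continuing, with rescaling, we obtain functions $a^{(j)}$ such that
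$$r\big(a^{(j)}(t)\big)\le2^{-j}\quad\text{and}\quad\big\|\mu_{N+j+1}(a^{(j+1)})-\mu_{N+j}(a^{(j)})\big\|\le2^{1-j}.$$
The function $a^{(p)}$ is a constant $a\in\mathcal A_{N+p}$. By (13),
$$\|a-\mu_N(a^{(0)})\|\le2^{-p}+\sum_{j<p}2^{1-j}\le4 .$$
Since $[ax,y]=0$, (12) gives
$$\Big|\sum_w[f_w,f_w]\int\alpha_w(t)\,x_w(t)\,\overline{y_w(\bar t)}\,dt\Big|\le4\|x\|\|y\|.$$
Taking the supremum over $p$ and the $\alpha_w$ gives (14). ∎

We need the relation between $x_w$ and the functions $x_{wi}$. In the notation of stage $N$, define $X_w\colon\Omega_{>N}\to G$, for $w\in W_{N-1}$, by
$$R^{-1}x^N(t)=\sum_w[f_w,f_w]\,f_w\otimes V_wX_w(t).$$
The operators $R$ and $V_w$ are $L$–unitary, and $(1\otimes P)R^{-1}=1\otimes P$. Therefore
$$\|X_w\|_{L^2}\le d^2\|x\|,\qquad x_{wi}(t)=[X_w(t),v_i],\qquad x_w(s,t)=\sqrt m\,\langle X_w(t),u_{j_w(s)}\rangle.\tag{15}$$
We define $Y_w$ from $y$ in the same way.

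*Until the end of the proof of Theorem 7.7, suppose that $A$ is an $\mathcal A$–invariant maximally $L$–positive subspace of $B_\infty$.* Then $A$ is closed and, by (1), $A'$ is $L$–negative.

**Definition 7.3.** Let $w\in W_N$ and $\varepsilon>0$. A measurable set $C\subset\Omega_{>N}$ is *$(w,\varepsilon)$–outer* if
$$\int_C|x_w(t)|^2\,dt\le\varepsilon^2\|x\|^2\quad\text{for all }x\in A,$$
and is *$(w,\varepsilon)$–inner* if
$$\int_C|y_w(\bar t)|^2\,dt\le\varepsilon^2\|y\|^2\quad\text{for all }y\in A'.$$
When $\varepsilon=1/(3d_N)$, we say simply *$w$–outer* and *$w$–inner*.

**Lemma 7.4.** *If $I$ is $w$–inner and $O$ is $w$–outer, then $\mathbb P(I\cap O)=0$, $\mathbb P(I)\le\frac12$ and $\mathbb P(O)\le\frac12$.*

**Proof.** Let $w\in W_N$ and $\varepsilon:=1/(3d_N)$. Write $\bar C$ for the image of a set $C$ under the involution. For $g\in L^2(\Omega_{>N})$, we have $\|gf_w\|\le d_N\|g\|$ and, for all $y\in B_\infty$,
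$$[y,gf_w]=\int y_w(\bar t)\overline{g(t)}\,dt.$$
By (2), $gf_w$ is within $\varepsilon\|g\|$ of $A$ if $g$ vanishes off $I$. Likewise, it is within $\varepsilon\|g\|$ of $A'$ if $g$ vanishes off $\bar O$.

Put $C:=I\cap O$, $z:=\chi_Cf_w$ and $z':=\chi_{\bar C}f_w$. The orthogonal projections of $z$ onto $A$ and of $z'$ onto $A'$ are $[\cdot,\cdot]$–orthogonal. Hence
$$\mathbb P(C)=|[z,z']|\le2\varepsilon d_N\mathbb P(C)=\tfrac23\mathbb P(C),$$
and $\mathbb P(C)=0$.

Now put $C:=I\cap\bar I$. The involution of $\Omega_{N+1}$ has no fixed point, so there are both even and odd real functions $g$ with $|g|=\chi_C$. For one of them, $z:=gf_w$ satisfies $[z,z]=-\mathbb P(C)$. The orthogonal projection $x$ of $z$ onto $A$ then satisfies $0\le[x,x]\le-\mathbb P(C)+\frac23\mathbb P(C)$. So $\mathbb P(I\cap\bar I)=0$, and $\mathbb P(I)\le\frac12$. The same argument with the $L$–negative subspace $A'$ gives $\mathbb P(O)\le\frac12$. ∎

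**Lemma 7.5.** *For each $w\in W_{N-1}$, there are a $(w,\varepsilon_{N-1})$–inner set $I_w$ and a $(w,\varepsilon_{N-1})$–outer set $O_w$ with $\mathbb P(I_w\cup O_w)\ge1-1/m_N$.*

**Proof.** Use the notation of stage $N$, and write $\varepsilon:=\varepsilon_{N-1}$. Let $j_w(s)>j_w(s')$, and let $x\in A$ and $y\in A'$ have norm at most $1$. Since $u_{j_w(\bar s')}=Lu_{j_w(s')}$, Lemma 5.1(b), (15), (14) and (7) give
$$\int|x_w(s,t)|\,|y_w(\bar s',\bar t)|\,dt\le m\eta(d^4+4)\le\frac{\varepsilon^2}{4m}.$$
By Lemma 4.1, there is a set $C_{s,s'}\subset\Omega_{>N}$ such that, for all these $x$ and $y$,
$$\int_{C_{s,s'}}|x_w(s,t)|^2dt\le\frac{\varepsilon^2}m\quad\text{and}\quad\int_{C_{s,s'}^c}|y_w(\bar s',\bar t)|^2dt\le\frac{\varepsilon^2}m .$$

Let $O_w$ be the union of the sets $\{s\}\times C_{s,s'}$, and $I_w$ the union of the sets $\{s'\}\times C^c_{s,s'}$. There are fewer than $m^2$ pairs, and each point of $\Omega_N$ has probability $1/m$. So $O_w$ is $(w,\varepsilon)$–outer and $I_w$ is $(w,\varepsilon)$–inner.

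For each $t$ and each pair, either $(s,t)\in O_w$ or $(s',t)\in I_w$. Hence, for each $t$, at most one $s$ has $(s,t)\notin I_w\cup O_w$. ∎

Fix these sets for all words. For $w\in W_{N-1}$, define $h_w$ and $\widehat I_w$ by (3), and put
$$h^*_w(t):=\#\{i:\ t\notin O_{wi}\},\qquad\widehat O_w:=\{(s,t):\ h_w^*(t)\le c_N+b_N(s_w-1)\}.$$

**Lemma 7.6.** *The set $\widehat O_w$ is $w$–outer, and the set $\widehat I_w$ is $w$–inner.*

**Proof.** Use the notation of stage $N$. Let $x\in A$ with $\|x\|\le1$. By (15), $X_w(t)=\sum_i[v_i,v_i]\,x_{wi}(t)v_i$. Let $\widetilde X(t)$ be the part of this sum over those $i$ with $t\notin O_{wi}$. By (11),
$$\|X_w-\widetilde X\|_{L^2}\le\varepsilon_N\sum_i\|v_i\|\le\frac1{10d}.$$
By Lemma 5.1(a), $\operatorname{dist}\big(\widetilde X(t),F_{h_w^*(t)}\big)\le\eta\|\widetilde X(t)\|$. By (10), $u_{j_w(s)}\perp F_{h_w^*(t)}$ whenever $(s,t)\in\widehat O_w$. Bessel's inequality, (15) and (7) now give
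$$\Big(\int_{\widehat O_w}|x_w|^2\Big)^{1/2}\le\Big(\int\operatorname{dist}\big(X_w(t),F_{h_w^*(t)}\big)^2dt\Big)^{1/2}\le\frac1{10d}+\eta(d^2+1)\le\frac1{3d}.$$

For $y\in A'$, apply the same argument to $Y_w(\bar t)$, discarding the terms with $t\in I_{wi}$. There remain $k-h_w(t)$ terms. If $(s,t)\in\widehat I_w$, then
$$k-h_w(t)\le c+b(\ell-s_w)=c+b(\bar s_w-1).$$
So $u_{j_w(\bar s)}\perp F_{k-h_w(t)}$ by (10), and the same estimate follows for $y_w(\bar s,\bar t)$ on $\widehat I_w$. ∎

**Theorem 7.7.** *No maximally $L$–positive subspace of $B_\infty$ is $\mathcal A$–invariant.*

**Proof.** We show that the sets $I_w$ obtained from $A$ satisfy (5), contrary to Lemma 4.3. Let $w\in W_{N-1}$. By (11), $I_w$ is $w$–inner and $O_w$ is $w$–outer. Lemmas 7.4 and 7.5 give
$$\tfrac38\le\tfrac12-1/m_N\le\mathbb P(I_w)\le\tfrac12 .$$

Except with probability $k_N/m_{N+1}\le1/\ell_N$, the point $t$ belongs to $I_{wi}\cup O_{wi}$ for every $i$, and then $h_w^*(t)\le h_w(t)$. If in addition $(s,t)\notin\widehat I_w\cup\widehat O_w$, then
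$$c_N+b_N(s_w-1)<h_w(t)<c_N+b_Ns_w .$$
For each $t$, this allows at most one value of $s_w$. So the complement of $\widehat I_w\cup\widehat O_w$ has probability at most $2/\ell_N$.

By Lemmas 7.4 and 7.6, the sets $I_w\cap\widehat O_w$ and $\widehat I_w\cap O_w$ are null. Hence $\mathbb P(I_w\setminus\widehat I_w)\le2/\ell_N$ and $\mathbb P(\widehat I_w\setminus I_w)\le1/m_N\le1/\ell_N$. This proves (5). ∎

## 8. Operators of slow growth and monotone sets

We first remove all semidefinite invariant subspaces.

**Theorem 8.1.** *There are a nonzero separable Krein space $B$ and commuting $L$–symmetric idempotents $E_w$ on $B$, indexed by the words, with the following properties.*

(a) *$E_\emptyset=1$, $E_w=\sum_iE_{wi}$, and $E_vE_w=0$ for distinct words of equal length.*

(b) *For every $x\ne0$, there are words $v,w$ with $[E_vx,x]<0<[E_wx,x]$.*

**Proof.** By Zorn's lemma, there is a maximal $\mathcal A$–invariant neutral subspace $K$ of $B_\infty$. It is closed, and $K'$ is also invariant. By (1) and Theorem 7.7, $K'\ne K$. Let $B:=K'\ominus K$, with the idempotents induced as in Lemma 2.3. Then (a) holds.

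Suppose that $x=Qy$ and that the numbers $[E_wx,x]=[E_wy,y]$ are all nonnegative or all nonpositive. For $z\in K$ and $a=\sum\alpha_wE_w\in\mathcal A_N$,
$$[z+ay,z+ay]=\sum_w|\alpha_w|^2[E_wy,y].$$
So the invariant subspace $K+\mathcal Ay$ is $L$–positive or $L$–negative. It is neutral by Lemma 7.1. By maximality $y\in K$, and so $x=0$. ∎

**Theorem 8.2.** *Let $Z$ be an uncountable compact subset of the unit circle, and let $\gamma\colon\{1,2,\dots\}\to\,]1,\infty[$ be nondecreasing and unbounded. Then there is an $L$–unitary operator $U$ on the space $B$ of Theorem 8.1 such that:*

(a) *$\sigma(U)\subset Z$, and $\|U^{\pm n}\|\le\gamma(n)$ for all $n\ge1$.*

(b) *The norm–closed algebra generated by $U$ is the closed span of the idempotents $E_w$.*

(c) *If $x\ne0$, the orbit $\{U^nx:n\ge0\}$ is neither $L$–positive nor $L$–negative.*

**Proof.** Let $Z_0$ be the set of condensation points of $Z$. It is nonempty, and every neighborhood of one of its points contains uncountably many of its points. Any finite family in $Z_0$ can therefore be approximated by a multiplicatively independent family in $Z_0$: choose the members in turn, avoiding countably many values each time.

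Put $\varepsilon:=\min(1,\gamma(1)-1)$ and $\kappa_N:=\sum_{w\in W_N}\|E_w\|$. We choose inductively $L$–unitary operators $U_N=\sum_{w\in W_N}\zeta_wE_w$, with multiplicatively independent $\zeta_w\in Z_0$, and positive integers $p_0<p_1<\cdots$.

Suppose that $U_N$ has been chosen. By Kronecker's theorem, we can take $p_N$ so large that $\gamma(p_N)\ge\kappa_{N+1}+1$ and
$$\min_{1\le n\le p_N}\|U_N^n-(1-2E_v)\|\le2^{-N}\qquad(|v|\le N).\tag{16}$$
Then take each $\zeta_{wi}$ so close to $\zeta_w$ that $\|U_{N+1}^n-U_N^n\|\le2^{-N-1}\varepsilon$ for $1\le n\le p_N$. The $U_N$ converge in norm to an $L$–unitary operator $U$, and
$$\|U^n-U_N^n\|\le2^{-N}\varepsilon\qquad(1\le n\le p_N).\tag{17}$$

(a) Since $U$ commutes with $U_N$, its spectrum lies within $\|U-U_N\|$ of $\sigma(U_N)\subset Z$. So $\sigma(U)\subset Z$. If $n\le p_0$, then $\|U^n\|\le1+\varepsilon\le\gamma(n)$. If $p_{N-1}<n\le p_N$, then $\|U^n\|\le\kappa_N+1\le\gamma(p_{N-1})\le\gamma(n)$.

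(b) The operator $U$ lies in the closed span of the $E_w$. Conversely, (16) and (17) show that every $1-2E_v$ is a norm limit of positive powers of $U$.

(c) If the orbit of $x$ is $L$–positive, then $q_L(U^nx-x)\ge0$ for all $n$. Passing to the limits just described gives $2[E_vx,x]=q_L(2E_vx)\ge0$ for all $v$. So $x=0$ by Theorem 8.1. The $L$–negative case is the same. ∎

**Theorem 8.3.** *Let $Z$ be a compact subset of the unit circle. Let $\gamma\colon\{1,2,\dots\}\to\,]1,\infty[$ be nondecreasing, with $\gamma(n)=O(n^p)$ for some $p$. Let $\mathcal U$ be the class of $L$–unitary operators $U$ on nonzero Krein spaces such that $\sigma(U)\subset Z$ and $\|U^n\|\le\gamma(n)$ for all $n\ge1$. Then the following conditions are equivalent.*

(a) *Every $U\in\mathcal U$ has an invariant maximally $L$–positive subspace.*

(b) *Every $U\in\mathcal U$ has an invariant $L$–positive or $L$–negative set other than $\{0\}$.*

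(c) *Either $\gamma$ is bounded or $Z$ is countable.*

**Proof.** Theorems 3.1 and 3.2 give (c)$\Rightarrow$(a). If the subspace in (a) is $\{0\}$, then the whole space is $L$–negative by (1), so (a)$\Rightarrow$(b). Theorem 8.2 gives (b)$\Rightarrow$(c). ∎

We conclude by returning to the monotone sets of [16, Example 3.1].

**Corollary 8.4.** *Let $E$ be the real space $\ell^2$, and let $\gamma$ be as in Theorem 8.2. There is a bounded linear bijection $U$ of $E\times E^*$ that preserves $\langle x,x^*\rangle$ and satisfies $\|U^{\pm n}\|\le\gamma(n)$ for all $n\ge1$, such that $\{(0,0)\}$ is the only nonempty monotone set invariant under $U$.*

**Proof.** Take $B$ and $U$ from Theorem 8.2. If either eigenspace of $L$ were finite dimensional, Krein's theorem [8] would give an invariant maximally $L$–positive subspace. As in the proof of Theorem 8.3, this would contradict Theorem 8.2(c).

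So both eigenspaces are separable and infinite dimensional. Hence there is a real linear isometry of $B$ onto $E\times E^*$ that carries $L$ to the map $(x,x^*)\mapsto(x^*,x)$. It carries $q_L$ to $\langle x,x^*\rangle$, and the $L$–positive sets to the nonempty monotone sets. The result now follows from Theorem 8.2. ∎
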